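# Weinstein's dispersion conjecture is false: dimensional crossover and exact travelling waves for the discrete NLS

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1999 Weinstein conjectured that every solution of the discrete nonlinear Schrödinger equation on $\mathbb Z^d$ with mass below the ground-state threshold disperses. We disprove this for every dimension $d$ and every power $\sigma\ge 2/d$. In dimension one we show that small mass forces dispersion if and only if $\sigma\ge3$. For this we construct exact, exponentially localized travelling waves of the standard discrete NLS. They exist for every power, including the cubic one, and for every speed in $(0.4344\ldots,2)$.

## 1. Introduction

Consider

$$i\dot u_n+(\Delta u)_n+|u_n|^{2\sigma}u_n=0,\qquad n\in\mathbb Z^d,\quad \sigma>0, \tag{1}$$

where $(\Delta u)_n=\sum_{|m-n|=1}(u_m-u_n)$. The flow is global on $\ell^2$. It conserves the mass $\|u\|_2^2$ and the energy

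$$H(u)=\|\nabla u\|_2^2-\frac{1}{\sigma+1}\|u\|_{2\sigma+2}^{2\sigma+2},\qquad \|\nabla u\|_2^2=\sum_{n}\sum_{j=1}^d|u_{n+e_j}-u_n|^2 .$$

Weinstein [16] proved that for $\sigma\ge2/d$ there is a threshold $\nu_{\rm th}>0$ such that ground states exist for larger masses and do not exist for smaller ones. In Section 3 of that paper he made the following conjecture.

> **Conjecture.** If $\|u(0)\|_2^2<\nu_{\rm th}$, then $\|u(t)\|_p\to0$ as $|t|\to\infty$ for every $p\in(2,\infty]$.

### Previous results

*Dispersion.* Stefanov and Kevrekidis [14, Theorem 3] proved the following.

> **(SK)** If $\sigma\ge3/d$ and $\|u(0)\|_2$ is sufficiently small, then $\|u(t)\|_p\to0$ for every $p>2$.

For lower powers, decay is known under stronger smallness assumptions. When $d=1$, it holds for $\sigma>2$ and small $\ell^{5/4}$ data [14, Theorem 4], and for $\sigma>3/2$ and small $\ell^1$ data (Mielke and Patz [11]). These results leave even the small-mass version of the conjecture open for $2\le\sigma<3$. The preprint [6] announces a proof of the full conjecture. Our theorems show that this statement cannot hold for (1).

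*Travelling waves.* For $d=1$, a *travelling solitary wave* is a solution

$$u_n(t)=e^{i\omega t}\phi(n-ct),\qquad c\neq0,$$

where $0\not\equiv\phi\in C^1(\mathbb R)$ and $\phi,\phi'$ decay exponentially. Their existence for (1) is a long-standing question. The obstacle is that every moving wave resonates with a linear mode and so tends to radiate.

Exponential asymptotics indicate that small single-humped waves of the cubic equation do radiate [12]. Bernier and Faou [2] constructed approximate travelling waves that persist for long finite times. Pelinovsky and Rothos [13] derived the third-order NLS as a normal form near $c=2$. That model has double-humped solitary waves according to numerics and formal asymptotics [4, 17]. I know of no previous proof that (1) itself has a travelling solitary wave, for any $\sigma$.

### New results

**Theorem A.** *Let $d\ge1$ and $\sigma\ge2/d$. There are $\delta>0$, $\nu_1\in(0,\nu_{\rm th})$ and an open, flow-invariant set $\mathcal O\subset\{u\in\ell^2:0<\|u\|_2^2<\nu_{\rm th}\}$ with the following properties. It contains data of every mass in $(\nu_1,\nu_{\rm th})$, and every solution in $\mathcal O$ satisfies $\|u(t)\|_\infty>\delta\|u(0)\|_2$ for all $t\in\mathbb R$.*

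So the conjecture fails in every case in which it was posed. Numerical studies of standing waves such as [5] make this plausible, and one might hope to repair the conjecture by lowering the threshold. Our main theorem shows that this is impossible when $d=1$ and $2\le\sigma<3$.

Let $y_*=4.4934\ldots$ be the first positive root of $\tan y=y$, and put $c_*=2/\sqrt{1+y_*^2}=0.4344\ldots$

**Theorem B.** *Let $d=1$ and $\sigma>0$.*

1. *For every $c$ with $c_*<|c|<2$, equation (1) has a sequence of travelling solitary waves of velocity $c$ whose amplitudes tend to $0$.*
2. *There is a sequence of travelling solitary waves $u^{j}$, with velocities tending to $2$, such that $\sup_t\|u^j(t)\|_r\to0$ for every $r\in[1,\infty]$ with $r>2\sigma/3$.*

**Corollary C.** *Let $d=1$. All solutions of sufficiently small mass satisfy $\|u(t)\|_\infty\to0$ if and only if $\sigma\ge3$.*

Thus the exponent in (SK) is sharp on $\mathbb Z$. Taking $r=1$ shows that the exponent $3/2$ in [11] cannot be lowered either. In particular, the cubic equation has non-decaying solutions that are arbitrarily small in $\ell^1$. The map $u_n\mapsto(-1)^ne^{-4it}\bar u_n$ transfers Theorem B and Corollary C to the defocusing equation.

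### The idea

Adami, Dovetta, Serra and Tilli [1] observed that two scaling laws coexist on a periodic metric graph, and that this produces a continuum of critical exponents. At the threshold mass they bound one Gagliardo–Nirenberg quotient by the two laws separately, which keeps almost-optimizers from degenerating. Theorem A turns that argument into an energy barrier for the flow. The endpoint $\sigma=2/d$ needs an additional strict inequality between best constants, in the spirit of [3].

Theorem B comes from the same kind of crossover in frequency space. The dispersion relation $2-2\cos k$ is quadratic at $k=0$, but in the moving frame it is cubic at $k=\pi/2$. A soliton of width $1/\varepsilon$ with carrier frequency $k$ should have mass of order

$$\varepsilon^{-1}(\varepsilon^2\cos k)^{1/\sigma}=\varepsilon^{(2+\vartheta)/\sigma-1}\qquad\text{when }\cos k=\varepsilon^{\vartheta},\quad 0\le\vartheta<1 .$$

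So every $\sigma\in[2,3)$ is mass-critical for one of these scalings and subcritical for others.

To get exact solutions at these scales we must cancel the radiation. We use a spatial-dynamics reduction, as in Iooss and Kirchgässner [7], followed by a reversible shooting argument. The mechanism by which two radiating humps bind is known from [4, 9, 10]. Rigorous lattice constructions such as [8] leave a small oscillatory tail. We remove the tail without computing its size: either one hump already decays, or a phase winds infinitely often and produces two-humped waves.

## 2. Proof of Theorem A

Put $p=2\sigma+2$ and

$$J_\sigma(u)=\frac{\|u\|_p^p}{\|u\|_2^{2\sigma}\|\nabla u\|_2^2},\qquad C_\sigma=\sup_{u\ne0}J_\sigma(u),\qquad \chi(u)=\frac{\|u\|_\infty}{\|u\|_2}.$$

By [16, Theorem 4.1 and (4.2)], for $\sigma\ge 2/d$ we have $C_\sigma<\infty$ and $\nu_{\rm th}^\sigma=(\sigma+1)/C_\sigma$. Hence, if $u$ has mass $\nu$,

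$$H(u)=\|\nabla u\|_2^2\Big(1-\Big(\frac{\nu}{\nu_{\rm th}}\Big)^{\sigma}\frac{J_\sigma(u)}{C_\sigma}\Big). \tag{2}$$

**Lemma 1.** *There are $\delta,\theta\in(0,1)$ such that $\chi(u)\le\delta$ implies $J_\sigma(u)\le(1-\theta)C_\sigma$.*

*Proof.* If $\sigma>2/d$, this follows from $J_\sigma(u)\le \chi(u)^{2\sigma-4/d}C_{2/d}$, as in [1].

Let $\sigma=2/d$. Let $C_{\mathbb R}$ be the best constant in $\|f\|_p^p\le C_{\mathbb R}\|f\|_2^{2\sigma}\|\nabla f\|_2^2$ on $\mathbb R^d$. It suffices to prove

$$J_\sigma(u)^{1/p}\le C_{\mathbb R}^{1/p}+C\chi(u)^{2\sigma/p}\qquad\text{and}\qquad C_{\mathbb R}<C_\sigma. \tag{3}$$

Normalize $\|u\|_2=1$. Let $f$ be the piecewise multilinear interpolant of $u$, and let $g(x)=u_{\lfloor x\rfloor}$. Jensen's inequality gives $\|f\|_2\le1$ and $\|\nabla f\|_2\le\|\nabla u\|_2$. On each unit cube, $|f-g|$ is at most the sum of the absolute differences of $u$ along the edges of that cube. Therefore

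$$\|f-g\|_p^p\le C\sum_{n,j}|u_{n+e_j}-u_n|^p\le C\chi(u)^{2\sigma}\|\nabla u\|_2^2 .$$

Since $\|u\|_p=\|g\|_p\le\|f\|_p+\|f-g\|_p$, the first inequality in (3) follows.

By [15], $C_{\mathbb R}$ is attained by a positive $H^1$ solution $R$ of $R-\Delta R=R^{p-1}$. By elliptic regularity $R$ is bounded and belongs to $H^3$. Use the unitary Fourier transform, and define $R_h$ by $\widehat{R_h}=\widehat R\,\mathbf 1_{[-1/h,1/h]^d}$. Then $\|R_h-R\|_{H^1}=o(h^2)$, so $\|R_h\|_p^p=\|R\|_p^p+o(h^2)$.

For $y\in[0,1]^d$ put $u^y_n=R_h(h(n+y))$. Parseval's identity for Fourier series gives $h^d\|u^y\|_2^2=\|R_h\|_2^2\le\|R\|_2^2$. It also gives, for some $c_1>0$ and all small $h$,

$$h^{d-2}\|\nabla u^y\|_2^2=\int\sum_j\frac{4\sin^2(h\xi_j/2)}{h^2}|\widehat{R_h}|^2d\xi\le\|\nabla R\|_2^2-c_1h^2 .$$

The average of $h^d\|u^y\|_p^p$ over $y$ is $\|R_h\|_p^p$. Since $d\sigma=2$, for small $h$ some $y$ satisfies

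$$J_\sigma(u^y)\ge\frac{\|R\|_p^p+o(h^2)}{\|R\|_2^{2\sigma}(\|\nabla R\|_2^2-c_1h^2)}>C_{\mathbb R}.\qquad\square$$

Summing the differences of $|u|^2$ along a lattice line gives the one-dimensional inequality $\|u\|_\infty^2\le\|u\|_2\|\nabla u\|_2$. Together with (2) and Lemma 1, it shows that

$$\chi(u)=\delta,\quad \|u\|_2^2<\nu_{\rm th}\qquad\Longrightarrow\qquad H(u)\ge\theta\|\nabla u\|_2^2\ge\theta\delta^4\|u\|_2^2 .$$

Mass and energy are conserved and $t\mapsto\chi(u(t))$ is continuous. Hence the open set

$$\mathcal O=\{u:\ 0<\|u\|_2^2<\nu_{\rm th},\ \ \chi(u)>\delta,\ \ H(u)<\theta\delta^4\|u\|_2^2\}$$

is invariant.

Let $\eta=\theta\delta^4/(8d)$, and choose $u$ with $J_\sigma(u)>(1-\eta)C_\sigma$. Lemma 1 gives $\chi(u)>\delta$. Multiply $u$ by a constant so that its mass is any given $\nu$ with $1-\eta<(\nu/\nu_{\rm th})^\sigma<1$. Since $\|\nabla u\|_2^2\le4d\nu$, identity (2) gives $H(u)<8d\eta\nu=\theta\delta^4\nu$. Thus $u\in\mathcal O$, and Theorem A is proved. $\square$

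## 3. The travelling-wave equation

From now on $d=1$, $q=2\sigma$, $D=-i\partial_x$ and $\hat f(\zeta)=\int f(x)e^{-i\zeta x}dx$. Put $s_*=1/y_*$. Fix a continuous function

$$s:(0,1]\to(s_*,\infty)\qquad\text{with}\qquad s(h)\to s_0\in(s_*,\infty]\quad\text{as }h\to0 .$$

Define

$$k=\arctan s,\quad c=2\sin k,\quad \varepsilon=h/s,\quad \mu=(\varepsilon^2\cos k)^{1/q},\quad \Omega=2-2\cos k-\varepsilon^2\cos k .$$

Direct substitution shows that

$$u_n(t)=\mu\,e^{i(kn-\Omega t)}\,U(\varepsilon(n-ct)) \tag{4}$$

solves (1) if $m(D)U=|U|^qU$, where

$$m(\zeta)=1+h^{-2}f_s(h\zeta),\qquad f_s(z)=2s^2\Big(1-\cos\frac zs\Big)-2s^3\Big(\frac zs-\sin\frac zs\Big).$$

Set $f_\infty(z)=z^2-z^3/3$. As $h\to0$, we have $f_s\to f_{s_0}$ and $m\to1+\zeta^2$ locally uniformly on $\mathbb C$.

Write $\|K\|_{(M)}=\int|K(x)|e^{M|x|}dx$.

**Lemma 2.** *For small $h$ there are real numbers $\xi\to0$ and $\lambda\to1$ such that $P(\zeta)=m(\xi+\lambda\zeta)$ satisfies*

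$$\frac1{P(\zeta)}=\frac{\gamma}{1+i\zeta}+\frac{\bar\gamma}{1-i\zeta}+\frac{\tau^2}{\kappa(\kappa-\zeta)}+\hat K(\zeta),\qquad\zeta\in\mathbb R\setminus\{\kappa\}, \tag{5}$$

*where the following hold.*

- **(H1)** *$\gamma\in\mathbb C$ and $\kappa,\tau>0$ are continuous in $h$. As $h\to0$, we have $\gamma\to\frac12$, $\kappa\to\infty$ and $\tau=O(1)$.*
- **(H2)** *$K(-x)=\overline{K(x)}$. For every $M\ge1$, the map $h\mapsto K$ is continuous in $\|\cdot\|_{(M)}$ for small $h$, and $\|K\|_{(M)}\to0$.*

*Proof.* **Real zeros of $f_{s_0}$.** For finite $s$ and $\eta=z/s$,

$$f_s(z)=2s^2(\eta-\sin\eta)(\psi(\eta)-s),\qquad\psi(\eta)=\frac{1-\cos\eta}{\eta-\sin\eta}.$$

We have $\psi\le0$ on $(-\infty,0)$. The derivative $\psi'(2y)$ has the sign of $\sin y\,(y\cos y-\sin y)$. So $\psi$ decreases from $\infty$ to $0$ on $(0,2\pi)$, with $\psi'<0$ there. Its later local maxima occur where $\tan y=y$, and they equal $1/y\le s_*$.

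Hence the real zeros of $f_{s_0}$ are a double zero at $0$ and a simple zero $z_0>0$, with $f_{s_0}'(z_0)<0$. This also holds when $s_0=\infty$. By Hurwitz's theorem, $f_s$ has a simple zero $z_h\to z_0$, which is real by conjugation symmetry.

**A uniform lower bound.** We claim that for some $\theta>0$ and all small $h$,

$$|f_s(z)|\ge C^{-1}\frac{|z|^2|z-z_h|}{(1+|z|)^2}\qquad(|\operatorname{Im}z|\le\theta). \tag{6}$$

In a thin horizontal strip,

$$|\eta-\sin\eta|\ge C^{-1}\min(|\eta|^3,|\eta|),\qquad |1-\cos\eta|\le C\min(|\eta|^2,1),$$

so $|\psi(\eta)|\le C/|\eta|$. Since $s>s_*$, there is $R_1>z_0+1$, independent of $s$, such that $|\psi(z/s)|\le s/2$ when $|z|\ge R_1$ and $|\operatorname{Im}z|\le\theta$. For these $z$,

$$|f_s(z)|\ge s^3|\eta-\sin\eta|\ge C^{-1}|z|,$$

which gives (6).

On $\{|z|\le R_1,\ |\operatorname{Im}z|\le\theta\}$, the functions $f_s(z)/(z^2(z-z_h))$ converge uniformly to $f_{s_0}(z)/(z^2(z-z_0))$. The limit has no zero there if $\theta$ is small. This proves (6).

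**Zeros of $m$.** Put $\kappa_1=z_h/h$. In the strip $|\operatorname{Im}\zeta|\le\theta/h$, inequality (6) gives

$$|m(\zeta)-1|\ge\begin{cases}C^{-1}|\zeta|^2,&|\zeta|\le\kappa_1/2,\\ C^{-1}\kappa_1|\zeta-\kappa_1|,&|\zeta|\ge\kappa_1/2.\end{cases}$$

Consequently, for a fixed $R_0\ge2$,

$$|m(\zeta)|\ge C^{-1}|\zeta|\qquad\text{if }|\operatorname{Im}\zeta|\le\theta/h,\quad|\zeta|\ge R_0,\quad|\zeta-\kappa_1|\ge1. \tag{7}$$

Apply Rouché's theorem twice. Comparison with $1+\zeta^2$ shows that $m$ has exactly two zeros $\xi\pm i\lambda\to\pm i$ in $|\zeta|<R_0$. Comparison with $m-1$ shows that $m$ has exactly one zero $\kappa_2$ in $|\zeta-\kappa_1|<1$, and it is real. These three zeros are simple and continuous in $h$, and $hm'(\kappa_2)\to f_{s_0}'(z_0)<0$.

Define

$$\kappa=(\kappa_2-\xi)/\lambda,\qquad\gamma=i/P'(i),\qquad\tau^2=-\kappa/P'(\kappa).$$

Then (H1) holds, and the three fractions on the right of (5) are the principal parts of $1/P$ at $i$, $-i$ and $\kappa$.

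**The remainder.** Define $\hat K$ by (5). It is real on $\mathbb R$, so $K(-x)=\overline{K(x)}$. Fix $M\ge1$. For small $h$, the function $\hat K$ is holomorphic on $|\operatorname{Im}\zeta|\le M+1$ and is $O(1/|\zeta|)$ at infinity there.

On the two lines $\operatorname{Im}\zeta=\pm(M+1)$, (7) and the convergence $P\to1+\zeta^2$ give $|1/P|\le C_M/(1+|\zeta|)$, uniformly in $h$. By dominated convergence, $1/P$ minus the first two fractions tends to $0$ in $L^2$ of these lines. The third fraction has $L^2$ norm $O(1/\kappa)$ there. So $\hat K\to0$ in $L^2$ of both lines. The same bound shows that $\hat K$ is continuous in $h$ in these norms.

Shifting the contour and using Plancherel's theorem gives the same conclusions for $e^{(M+1)|x|}K$ in $L^2(\mathbb R)$. The Cauchy–Schwarz inequality now yields (H2). $\square$

In view of (5), we look for decaying solutions of

$$\begin{gathered}a'=-a+\gamma N(v),\qquad b'=b-\bar\gamma N(v),\qquad w'=i\kappa w-i\tau N(v),\\ v=a+b+\frac\tau\kappa w+K*N(v),\end{gathered} \tag{8}$$

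with $N(v)=|v|^qv$. The variable $w$ describes the radiation.

## 4. Cancelling the radiation

Let $Q(x)=(\sigma+1)^{1/(2\sigma)}\operatorname{sech}^{1/\sigma}(\sigma x)$, so that $Q-Q''=Q^{q+1}$.

**Proposition 3.** *Assume (H1) and (H2). For each $h$ in some sequence tending to $0$, system (8) has a continuous solution with $a,b,w,v$ decaying exponentially at both ends. Moreover, there is $X=X(h)\in(0,\infty]$ such that, along this sequence,*

$$\sup_{x\le X}|v(x)-Q(x)|\to0,\qquad|v(x)|\le Ce^{-|x|}\quad(x\le X),$$

*with $C$ independent of $h$. If $X<\infty$, then $|v(X+x)|=|v(X-x)|$ for all $x$.*

In the proof, $h$ is small, constants do not depend on $h$, and $o(1)$ refers to $h\to0$. We replace $N$ by the globally Lipschitz function

$$N(v)=\min(|v|,Q(0)+1)^q\,v.$$

The conclusions of the proposition show that this cut-off is inactive on the solutions obtained.

### Step 1. Reduction to an ODE

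Write

$$Z=(a,b,w),\quad\Lambda=\operatorname{diag}(-1,1,i\kappa),\quad\Gamma=(\gamma,-\bar\gamma,-i\tau),\quad\ell(Z)=a+b+\tfrac\tau\kappa w .$$

Note that $|e^{\Lambda x}|\le e^{|x|}$ and $|\Gamma|\le C$. System (8) with $Z(0)=Z_0$ is equivalent to

$$v(x)=\ell\Big(e^{\Lambda x}Z_0+\int_0^xe^{\Lambda(x-y)}\Gamma N(v(y))\,dy\Big)+(K*N(v))(x).$$

Consider the continuous functions with finite norm $\sup_x e^{-M|x|}|v(x)|$. On this space the right side has Lipschitz constant at most $C/(M-1)+C\|K\|_{(M)}$. This is at most $1/2$ for a fixed large $M$ and small $h$.

So there is a unique solution in this space. It is uniformly Lipschitz in $Z_0$ and continuous in $h$. Define $V(Z_0)=v(0)$. Then $V(0)=0$, and the last equation of (8) gives

$$\operatorname{Lip}\big(Z\mapsto V(Z)-a-b\big)=o(1). \tag{9}$$

The function space is translation invariant, so uniqueness gives $v(x)=V(Z(x))$ for all $x$. Thus $Z$ solves the globally Lipschitz ODE

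$$Z'=\Lambda Z+\Gamma G(Z),\qquad G=N\circ V. \tag{10}$$

Conversely, by uniqueness for (10), every solution of (10) gives a solution of (8) with $v=V(Z)$.

By (9),

$$|G(Z)-G(\tilde Z)|\le C\min\{1,(|Z|+|\tilde Z|)^q\}\big(|a-\tilde a|+|b-\tilde b|+o(1)|w-\tilde w|\big). \tag{11}$$

Since $\operatorname{Re}\Lambda$ is bounded, there is $C_0\ge1$ such that all solutions satisfy

$$|Z(x)|\le e^{C_0|x-y|}|Z(y)|. \tag{12}$$

Let $S(a,b,w)=(\bar b,\bar a,\bar w)$. System (8) is invariant under multiplication by unit complex numbers. By (H2) it is also invariant under $(Z(x),v(x))\mapsto(SZ(-x),\overline{v(-x)})$. Hence

$$V(e^{i\varphi}Z)=e^{i\varphi}V(Z),\qquad V(SZ)=\overline{V(Z)},$$

and (10) has the same two symmetries.

### Step 2. The orbit that decays at $-\infty$

Put

$$Z^0=(a^0,b^0,0)=\tfrac12(Q-Q',\,Q+Q',\,0),\qquad \beta=\lim_{x\to-\infty}e^{-x}Q(x)>0 .$$

Consider the equation

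$$Z(x)=(0,\beta e^x,0)+\int_{-\infty}^xe^{\Lambda(x-y)}\Gamma G(Z(y))\,dy. \tag{13}$$

Take $x_0$ large, independently of $h$, and use the norm $\sup_{x\le-x_0}e^{-x}|Z(x)|$. By (11), the right side is a uniform contraction on the ball of radius $2\beta$. It depends continuously on $h$, by dominated convergence.

Extend the fixed point to $\mathbb R$ by (10). The resulting solution $Z$ never vanishes, satisfies (13) everywhere, and is continuous in $h$ locally uniformly in $x$. By (11)–(13),

$$|Z(x)|\le Ce^{x},\qquad|w(x)|\le Ce^{(q+1)x}\qquad(x\le0). \tag{14}$$

The function $Z^0$ satisfies (13) up to an error $o(1)e^x$. Indeed,

$$(a^0)'=-a^0+\tfrac12Q^{q+1},\qquad (b^0)'=b^0-\tfrac12Q^{q+1},$$

and (9) gives $|G(Z^0)-Q^{q+1}|\le o(1)Q^{q+1}$. For the third component, integration by parts gives

$$\int_{-\infty}^xe^{i\kappa(x-y)}Q(y)^{q+1}dy=O(e^x/\kappa).$$

So on each half-line $(-\infty,L]$, the bounded function $\mathcal E(x)=e^{-x}|Z(x)-Z^0(x)|$ satisfies

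$$\mathcal E(x)\le o(1)+C_L\int_{-\infty}^xe^{qy}\mathcal E(y)\,dy .$$

Gronwall's inequality gives

$$Z\to Z^0\quad\text{and}\quad v\to Q\quad\text{locally uniformly.} \tag{15}$$

By the equations for $a$ and $b$, we also have $|b|^2-|a|^2\to QQ'$ in $C^1_{\rm loc}$. The limit has a simple zero at $0$. Hence $|b|^2-|a|^2$ has a unique zero $x_h$ near $0$. It is continuous in $h$ and tends to $0$, and $a(x_h)b(x_h)\to Q(0)^2/4$.

Replace $Z$ by $e^{-i\varphi}Z(\cdot+x_h)$, where $\varphi=\frac12\operatorname{Arg}(a(x_h)b(x_h))$. This preserves (14), (15) and continuity in $h$. Now $a(0)=\overline{b(0)}$, so

$$Z(0)-SZ(0)=(0,0,2i\alpha),\qquad\alpha=\operatorname{Im}w(0)\in\mathbb R. \tag{16}$$

From now on $Z$ denotes this orbit.

### Step 3. An approximate conservation law

We claim that for all $x$,

$$|I(x)|\le C|Z(x)|^{q+2},\qquad\text{where}\quad I=\frac{a\bar b}{\gamma}+\frac12\Big(1+\frac i\kappa\Big)|w|^2. \tag{17}$$

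Write $g=N(v)$ and $\ell=\ell(Z(x))=v-K*g$. From (8),

$$\ell'=b-a+i\tau w+(\gamma-\bar\gamma-i\tau^2/\kappa)\,g. \tag{18}$$

In particular $|\ell'|\le C|Z|$.

The function $v=V(Z)$ is locally Lipschitz, with $|v'|\le C\kappa|Z|$ almost everywhere. So $L_v=\operatorname{ess\,sup}|v'|/|Z|$ is finite. From $v'=\ell'+K*g'$ and (12) we get $L_v\le C+C\|K\|_{(C_0)}L_v$, hence $L_v\le C$. Therefore

$$|g|+|g'|\le C|Z|,\qquad|g|\le C|Z|^{q+1}. \tag{19}$$

System (8) gives $(a\bar b/\gamma)'=g\bar b-a\bar g$ and $(|w|^2/2)'=\operatorname{Re}(i\tau w\bar g)$. The coefficient of $g$ in (18) is purely imaginary, and $\bar gv$ is real. It follows that

$$\begin{aligned}\operatorname{Re}I'&=\operatorname{Re}(\bar g\ell')=F(v)'-\operatorname{Re}\big(\bar g\,(K*g')\big),\\ \operatorname{Im}I'&=-\operatorname{Im}(\bar g\ell)=\operatorname{Im}\big(\bar g\,(K*g)\big),\end{aligned}$$

where $F(v)=\int_0^{|v|}N(r)\,dr\le C|Z|^{q+2}$.

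Fix $x$ and put

$$A(y)=\int_{-\infty}^x\bar g(t)g(t-y)\,dt,\qquad B(y)=\int_{-\infty}^x\bar g(t)g'(t-y)\,dt .$$

Integrate the two identities from $-\infty$ to $x$ and use $K(-y)=\overline{K(y)}$. This gives

$$\begin{aligned}\operatorname{Re}I(x)&=F(v(x))-\frac12\int K(y)\big(B(y)+\overline{B(-y)}\big)dy,\\ \operatorname{Im}I(x)&=\frac1{2i}\int K(y)\big(A(y)-\overline{A(-y)}\big)dy .\end{aligned}$$

Fubini's theorem applies by (12), (14), (19) and (H2). A change of variable, together with an integration by parts for $B$, gives

$$\begin{aligned}A(y)-\overline{A(-y)}&=-\int_x^{x+y}\bar g(t)g(t-y)\,dt,\\ B(y)+\overline{B(-y)}&=g(x)\bar g(x+y)-\int_x^{x+y}\bar g(t)g'(t-y)\,dt .\end{aligned}$$

Only points within distance $|y|$ of $x$ appear on the right. By (12) and (19), both expressions are bounded by

$$C(1+|y|)e^{(q+2)C_0|y|}|Z(x)|^{q+2}.$$

Now (17) follows from (H2).

### Step 4. The approach to the origin

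Let $T$ be large and put $\delta=a^0(T)$. Then $\delta\asymp e^{-T}$, and $b^0(T)/\delta\to0$ as $T\to\infty$.

In Steps 4 and 5 all constants are independent of $T$ as well as $h$. We first fix $T$ large and then take $h\le h_0(T)$. In particular we may assume

$$|Z(T)-Z^0(T)|\le\delta^{1+q},\qquad|\gamma-\tfrac12|+\kappa^{-1}\le\delta^q. \tag{20}$$

Thus $|b(T)|<|a(T)|$ and $|Z(T)|\le2\delta$. Define

$$X=\inf\{x\ge T:\ |b(x)|\ge|a(x)|\}\in(T,\infty].$$

Wherever $|b|\le|a|$, (17) and $|\gamma|\ge1/3$ give $|Z|^2\le8|a|^2+C|Z|^{q+2}$. So there is $r_0>0$, independent of $T$ and $h$, such that along the orbit

$$|b|\le|a|,\quad |Z|\le r_0\qquad\Longrightarrow\qquad|Z|\le3|a|,\quad |\gamma G(Z)|\le\tfrac12|a|. \tag{21}$$

As long as these conditions hold after $T$, we have $|a|'\le-|a|/2$, and so $|Z|\le6\delta<r_0$. By continuity they hold on all of $[T,X]$. Hence

$$\int_T^X|a|^q\le C\delta^q. \tag{22}$$

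Since $a'/a=-1+O(|a|^q)$ there, (20) and (22) give

$$a(x)=\delta e^{T-x}\big(1+O(\delta^q)\big),\qquad|Z(x)|\le3|a(x)|\asymp e^{-x}\qquad(T\le x\le X). \tag{23}$$

For our fixed $T$, (14), (15) and (23) imply

$$|Z(x)|+|v(x)|\le C e^{-|x|}\quad(x\le X),\qquad\sup_{x\le X}|v-Q|\to0. \tag{24}$$

**If $X(h)=\infty$ for a sequence $h\to0$, the proposition is proved.** So we assume from now on that $X(h)<\infty$ for all small $h$.

At $x=X$, (21) gives $|b|'\ge|a|/2$ and $|a|'\le-|a|/2$. The first crossing of $|a|=|b|$ after $T$ is therefore transversal, and $X$ is continuous in $h$.

### Step 5. The phases at $X$

Put $\rho=|a(X)|=|b(X)|$, so that $0<\rho\le2\delta$. By (17), (20) and (23), at $x=X$ we have

$$a\bar b=-\tfrac14|w|^2+O(\delta^q\rho^2).$$

Taking absolute values gives $|w(X)|=2\rho(1+O(\delta^q))$. Also $\overline{ab}=(a\bar b)\,\bar a/a$, and $\bar a/a=1+O(\delta^q)$ by (23). Thus

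$$\overline{a(X)b(X)}=-\rho^2\big(1+O(\delta^q)\big). \tag{25}$$

To find the phase of $w(X)$, we compare $Z$ with the reversed solution $W(x)=SZ(-x)$. Put

$$Y=Z-W=(y_1,y_2,y_3),\qquad \Xi=G(Z)-G(W).$$

By (10) and (16),

$$Y'=\Lambda Y+\Gamma\Xi,\qquad Y(0)=(0,0,2i\alpha).$$

By (14) and (23), $|W|\le C|a|$ on $[T,X]$, and the third component of $W(X)$ is $O(\rho^{q+1})$. Hence

$$y_3(X)=w(X)\big(1+O(\delta^q)\big),\qquad|y_2(X)|\le C\rho\le C|y_3(X)|. \tag{26}$$

In particular $Y\not\equiv0$, so $\alpha\ne0$.

*On $[0,T]$.* Let $\tilde Y=Y-(0,0,2i\alpha e^{i\kappa x})$. Then $\tilde Y(0)=0$ and $\tilde Y'=\Lambda\tilde Y+\Gamma\Xi$. By (11), $|\Xi|\le C|\tilde Y|+o(1)|\alpha|$. After decreasing $h_0(T)$, Gronwall's inequality gives

$$|\tilde Y(T)|\le o(1)e^{CT}|\alpha|\le\delta^q|\alpha|. \tag{27}$$

*On $[T,X]$.* Let $Y_*=\max_{[T,X]}|Y|$. By (11) and (22),

$$\int_T^X|\Xi|\le C\delta^qY_*.$$

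Integrate the equations for $y_1$ and $y_3$ forward from $T$, and the equation for $y_2$ backward from $X$. All three propagators then have modulus at most $1$. Using (27) and (26), we obtain on $[T,X]$

$$|y_1|+|y_3|\le C|\alpha|+C\delta^qY_*,$$

$$|y_2|\le C|y_3(X)|+C\delta^qY_*\le C|\alpha|+C\delta^qY_* .$$

Since $\delta$ is small, $Y_*\le C|\alpha|$. The equation for $y_3$ and (27) now give $y_3(X)=2i\alpha e^{i\kappa X}+O(\delta^q|\alpha|)$. By (26),

$$w(X)=2i\alpha e^{i\kappa X}\big(1+O(\delta^q)\big). \tag{28}$$

The error here is relative to $\alpha$, so no lower bound on $|\alpha|$ is needed.

### Step 6. Winding

By (25) and (28),

$$w(X)^2\,\overline{a(X)b(X)}=4\alpha^2\rho^2e^{2i\kappa X}(1+E),\qquad|E|\le C\delta^q\le\tfrac12 .$$

This identity defines $E$ as a continuous function of $h$. Since $\alpha$ is real and nonzero,

$$\Theta(h)=2\kappa X+\operatorname{Arg}(1+E)$$

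is a continuous argument of the left side. Moreover $\Theta(h)\ge2\kappa T-\pi/2\to\infty$ as $h\to0$. By the intermediate value theorem, $\Theta(h)\in2\pi\mathbb Z$ for a sequence $h\to0$.

For such an $h$, choose $\varphi$ so that $e^{i\varphi}w(X)$ is real. Then $e^{2i\varphi}a(X)b(X)>0$. Since $|a(X)|=|b(X)|$, this means

$$e^{i\varphi}a(X)=\overline{e^{i\varphi}b(X)}.$$

So $e^{i\varphi}Z(X)$ is a fixed point of $S$. By reversibility and uniqueness,

$$e^{i\varphi}Z(X+x)=S\big(e^{i\varphi}Z(X-x)\big)\qquad\text{for all }x .$$

Thus $|Z|$ and $|v|$ are even about $X$. Together with (24), this proves Proposition 3. $\square$

## 5. Proofs of Theorem B and Corollary C

Apply Proposition 3 to the data of Lemma 2. Taking Fourier transforms in (8) and using (5), we get $P\hat v=\widehat{N(v)}$ on $\mathbb R\setminus\{\kappa\}$. Hence $P(D)v=|v|^qv$ in the sense of distributions.

The operator $P(D)$ is a nonzero multiple of $\partial_x$ plus a finite linear combination of translations. So $v\in C^1$ and $v'$ decays exponentially. The function $U(x)=e^{i\xi x}v(\lambda x)$ solves $m(D)U=|U|^qU$. Therefore (4) is a travelling solitary wave of velocity $c=2\sin k$, with

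$$\phi(y)=\mu e^{iky}U(\varepsilon y),\qquad\omega=kc-\Omega .$$

By Proposition 3, $|v(x)|\le C(e^{-|x|}+e^{-|x-2X|})$, where the second term is absent if $X=\infty$. Since $\varepsilon=h/s$ and $\cos k\le1/s$, we obtain for $1\le r\le\infty$

$$\sup_t\|u(t)\|_r\le C\mu\,\varepsilon^{-1/r}\le C\,h^{\frac1\sigma-\frac1r}\,s^{\frac1r-\frac3{2\sigma}}. \tag{29}$$

*Theorem B, part 1.* Given $c\in(c_*,2)$, take the constant function $s=c/\sqrt{4-c^2}>s_*$. The waves have velocity $c$, and (29) with $r=\infty$ shows that their amplitudes tend to $0$. The reflection $n\mapsto-n$ gives negative velocities.

*Theorem B, part 2.* Take $s(h)=e^{1/h}$. Then $c\to2$. If $r>2\sigma/3$, the exponent of $s$ in (29) is negative, so the right side tends to $0$. $\square$

*Corollary C.* For $\sigma\ge3$ the assertion is (SK). For $\sigma<3$, part 2 of Theorem B with $r=2$ gives travelling solitary waves of arbitrarily small mass. For each of them, $\|u(t)\|_\infty$ is a nonzero periodic function of $t$, so it does not tend to $0$. $\square$

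**What is not decided here.** The proof does not determine whether the one-hump alternative $X=\infty$ ever occurs. It says nothing about stability or about speeds $|c|\le c_*$. For $d\ge2$, Theorem A disproves the conjecture, but we do not decide whether some smaller positive mass forces dispersion when $2/d\le\sigma<3/d$.
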